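\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\<{\langle}
\def\>{\rangle}
\def\d{\,{\rm d}}
\def\div{{\rm div}}
\def\R{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\one{\mathbf{1}}

\begin{document}

\title{From Newton's law for point charges to the Kac model and the Landau-Coulomb equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
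We consider $N$ point charges in a ball, moving by Newton's law under the exact Coulomb force. There is no cut-off, no screening and no noise in the interior. At the wall the particles are re-injected or diffusely reflected. We show that, as the charge tends to zero, their joint density converges in $L^1$ to the solution of the Liouville equation of the Kac model, or of its isotropic average. The time scale is the one predicted by Landau, with the Coulomb logarithm. Letting $N\to\infty$ gives the nonlinear Landau-Coulomb equation for all times. We also construct vessels with specular walls in which the purely Hamiltonian dynamics converges to radial solutions of this equation.
\end{abstract}

\section{Introduction}

The collisional theory of plasmas rests on the equation proposed by Landau in 1936 \cite{Landau}. For a space-homogeneous gas it reads
\begin{equation}\label{Landau}
\p_t f(v)=\div_v\int_{\R^3}A(v-w)\big(\nabla f(v)f(w)-f(v)\nabla f(w)\big)\d w,\qquad f(0)=f^0,
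\end{equation}
where
$$
A(z):=\frac{\Pi(z)}{|z|},\qquad \Pi(z):=\operatorname{Id}-\frac{z\otimes z}{|z|^2}.
$$
Behind this equation is a claim about mechanics. Let $N$ particles of unit mass and squared charge $\lambda$ obey
\begin{equation}\label{Newton}
\dot x^i=v^i,\qquad \dot v^i=\sigma\lambda\sum_{j\neq i}E(x^i-x^j),\qquad E(x):=\frac{x}{|x|^3},
\end{equation}
with $\sigma=1$, or $\sigma=-1$ for gravitation. The claim is that their velocity distribution follows \eqref{Landau} at the rate $2\pi n\lambda^2\log\Lambda$. Here $n$ is the number density and $\Lambda$ is the ratio of the largest to the smallest relevant impact parameter. The \textit{Coulomb logarithm} $\log\Lambda$ is inserted by hand, since the integral over impact parameters diverges at both ends.

The work of Prigogine-Balescu \cite{PB} and Kac \cite{Kac} suggests a justification in two steps. The first step leads from \eqref{Newton} to the linear master equation
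\begin{equation}\label{master}
\p_tf_N=\cL_Nf_N:=\frac1N\sum_{i<j}\div_{v^i-v^j}\big[A(v^i-v^j)\nabla_{v^i-v^j}f_N\big],\qquad \nabla_{v^i-v^j}:=\nabla_{v^i}-\nabla_{v^j},
\end{equation}
also called the Liouville equation of the Kac model; see \cite{KL}. The second step, \textit{propagation of chaos}, leads from \eqref{master} to \eqref{Landau}.

The second step is now complete. Miot-Pulvirenti-Saffirio \cite{MPS} obtained the Landau hierarchy from a regularised version of \eqref{master}. Carrillo-Guo \cite{CG} removed the regularisation by extending to \eqref{master} the decay of the Fisher information found by Guillen-Silvestre \cite{GS}. Propagation of chaos was then proved by Feng-Wang \cite{FW} and by Tabary \cite{Tabary}, and made quantitative in \cite{FW2}. These works start from a model in which the matrix $A$ is already present.

Much less is known if one starts from Newton's law. For smooth potentials, Bobylev-Pulvirenti-Saffirio \cite{BPS} proved consistency with \eqref{Landau} at time zero, and Winter \cite{Winter} derived the equation from a truncated hierarchy. Duerinckx-Saint-Raymond \cite{DSR} obtained the collisional correction near equilibrium on times shorter than the kinetic one. Linear Landau equations for a tagged particle are derived in \cite{Catapano,BLB}. The closest result for the Coulomb singularity is that of Le Bihan \cite{LeBihan}, who obtains the linearised equation and the Coulomb logarithm for the equilibrium fluctuations of a dilute gas with a truncated potential. The long-time derivation of the Boltzmann equation by Deng-Hani-Ma \cite{DHM} concerns hard spheres. To our knowledge, neither \eqref{master} nor the nonlinear equation \eqref{Landau} has been derived from the force in \eqref{Newton}.

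Our main contribution is to carry out the first step for this force, for particles confined to a vessel. The only randomness in the dynamics is at the wall, and we show that for radial solutions it can be removed as well. We take the weak-coupling limit at fixed $N$, as Liverani-Olla \cite{LO} and Dolgopyat-Liverani \cite{DL} did for smooth interactions in the theory of heat conduction. The difficulty here is that each dyadic length between $\lambda$ and $1$ contributes equally to the limit, so all these scales must be controlled with no logarithmic loss.

\subsection{Main results}

Let $D$ be the unit ball of $\R^3$ and $\Gamma:=D^N\times\R^{3N}$, with points $Z=(X_N,V_N)$. Inside $D$ the particles obey \eqref{Newton}. When a particle reaches $y\in\p D$ with velocity $v$, we apply one of the following laws.
\begin{itemize}
\item[(K)] \textit{Knudsen's elastic diffuse reflection} (see \cite{CPSV}). The particle restarts from $y$ with velocity $|v|\omega$, where $\omega$ has the law $\pi^{-1}(\omega\cdot y)_-\d\omega$.
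\item[(R)] \textit{Re-injection}. The particle keeps its velocity and restarts from a point $y'\in\p D$ with the law $\pi^{-1}(y'\cdot v/|v|)_-\d y'$.
\end{itemize}
Neither law changes the speed of a particle, and (R) does not change its velocity. The relaxation described below is therefore due to the Coulomb force alone.

We stop the motion at the first time $t_\infty$ at which it ceases to be defined, and set $P^\lambda_t\vphi(Z):=\EE_Z[\vphi(Z_t);t<t_\infty]$. Both laws preserve the flux $|v\cdot y|\d y\d v$ and are symmetric under time reversal. By Liouville's theorem and induction on the number of wall hits, the adjoint of $P^\lambda_t$ is $\cR P^\lambda_t\cR$, where $\cR$ reverses all velocities. Thus $P^\lambda_t$ is a strongly continuous contraction semigroup on $L^1(\Gamma)$, and an initial density $F_N^0$ evolves into
$$
F_N^\lambda(t)=\cR P_t^\lambda\cR F_N^0 .
$$

We write $\<\vphi\>$ for the average of $\vphi$ over all positions and, in case (K), also over the directions of all velocities. The limit operator is $\cL\psi:=\<\cL_N\psi\>$, acting on functions with $\psi=\<\psi\>$. In case (R) it is exactly $\cL_N$. In case (K) we use the energies $e_i=|v^i|^2/2$ and the notation $\p_{ij}=\p_{e_i}-\p_{e_j}$. We have $A(v-w)v=A(v-w)w$, and the angular mean of $v\cdot A(v-w)v$ is $\frac23\min(|v|,|w|)^2/\max(|v|,|w|)$. Hence
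\begin{equation}\label{iso}
\cL\psi=\frac{\kappa}{N}\sum_{i<j}\frac{1}{\sqrt{e_ie_j}}\,\p_{ij}\big(\min(e_i,e_j)^{3/2}\p_{ij}\psi\big),\qquad \kappa:=\frac{2\sqrt2}{3}.
\end{equation}

\begin{definition}[Weak solutions of the master equation]\label{weak}
Let $\cD$ be the space of smooth functions with compact support in $\{v^i\neq0,\ v^i\neq v^j\text{ for all }i\neq j\}$ in case (R). In case (K), let it be the space of smooth functions of the energies with compact support in $(0,\infty)^N$. A weak solution is a function $f_N=\<f_N\>$ such that
$$
\int f_N(t)\psi-\int f_N(0)\psi=\int_0^t\!\!\int f_N(s)\cL\psi\d s\qquad\text{for all }\psi\in\cD,\ t\geq0.
$$
\end{definition}

By Proposition \ref{core} below, bounded weak solutions are unique, and $\cL$ generates a contraction semigroup $S_t$ in $L^1$. We measure time with Landau's collision frequency
\begin{equation}\label{nu}
\nu:=2\pi\,\frac{N}{|D|}\,\lambda^2\log\frac1\lambda .
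\end{equation}
Our main result is the following.

\begin{theorem}[From Newton to Kac]\label{main}
Let $N\geq2$ and $\sigma=\pm1$, and consider either wall law. For every probability density $F_N^0$ on $\Gamma$ and all $0<t_0<t_1$,
$$
\lim_{\lambda\to0}\ \sup_{t\in[t_0,t_1]}\big\|F^\lambda_N(t/\nu)-S_t\<F^0_N\>\big\|_{L^1(\Gamma)}=0 .
$$
If $F_N^0=\<F_N^0\>$, one can take $t_0=0$.
\end{theorem}

Now let the particles be initially independent with a common density $f^{\rm in}(x,v)$. Let $f^0$ be its velocity marginal, averaged over directions in case (K).

\begin{assumption}\label{data}
In case (K), $f^0$ is bounded by a multiple of a Maxwellian. In case (R), $f^0$ is bounded, has mean zero, satisfies $\int f^0|v|^2=3$, has a finite moment of some order larger than $6$, and $\int(1+|v|)^3|\nabla f^0|^2/f^0<\infty$.
\end{assumption}

Equation \eqref{Landau} then has a unique global bounded classical solution $f$; see \cite{GS,FW}.

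\begin{theorem}[From Newton to Landau]\label{chaos}
Under Assumption \ref{data}, for every $t>0$ and $m\geq1$, the $m$-particle marginals satisfy
$$
\lim_{N\to\infty}\ \lim_{\lambda\to0}\ F^\lambda_{N,m}(t/\nu)=\big(f(t)/|D|\big)^{\otimes m}.
$$
The limit in $N$ holds strongly in $L^1$ in case (R), and weakly as measures in case (K).
\end{theorem}

In the last result, the initial configuration is the only random object. We denote by $d_{\rm BL}$ the bounded Lipschitz distance.

\begin{theorem}[Hamiltonian derivation]\label{mirror}
Let $f^0$ be a radial probability density bounded by a multiple of a Maxwellian. There are $\lambda_N\to0$ and vessels $D\subset D_N\subset(1+1/N)D$, each bounded by finitely many pieces of planes and spheres, with the following property. Let $N$ particles start independently with density $\one_D(x)f^0(v)/|D|$. Let them move by \eqref{Newton}, with $\sigma=1$ and $\lambda=\lambda_N$, and be specularly reflected at $\p D_N$. Then their empirical measure $\mu_N$ in phase space satisfies, for every $t_1>0$,
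$$
\lim_{N\to\infty}\int_0^{t_1}\EE\,d_{\rm BL}\big(\mu_N(t/\nu),\ \one_Df(t)/|D|\big)\d t=0 .
$$
\end{theorem}

\begin{remark}
The charge tends to zero before $N$ tends to infinity. The vessel is thus much smaller than the Debye length, and its radius is the largest impact parameter. The wall supplies the mixing of positions. The law (K) forces isotropy, so only (R), which is not Hamiltonian, reaches non-radial solutions. The vessels $D_N$ are rough on scales that depend on $N$, and we obtain them by a probabilistic argument. We do not treat the regime $N\lambda\sim1$ or a fixed smooth vessel with specular walls. Nor do we treat the weak-coupling limit of \cite{BPS}.
\end{remark}

We use the method of perturbed test functions \cite{PSV}, with one corrector for each dyadic piece of the force. All errors are measured in $L^1(\Gamma)$, where the dynamics is a contraction, so we never have to follow an interacting trajectory through a close encounter. The key observation concerns free motion in a ball. A change of the initial velocity acts on the whole path after the first wall hit as a rotation and a change of clock.

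The paper is organised as follows. In Section \ref{s2} we use this observation to show that encounters which follow a wall hit do not contribute to the Coulomb logarithm. Section \ref{s3} computes the remaining contribution and proves Theorem \ref{main}. Sections \ref{s4} and \ref{s5} prove Theorems \ref{chaos} and \ref{mirror}.

\section{Uniform estimates of the correctors}\label{s2}

We begin by stating the estimate that this section proves. In Sections \ref{s2} and \ref{s3}, we fix $N$ and $\psi\in\cD$. We choose $s_0>0$ such that all speeds lie in $(s_0,1/s_0)$ on the support of $\psi$. All test functions and correctors vanish outside this range, and the velocity integrals that estimate them are restricted to it. Constants may depend on $N$ and $\psi$, but not on $r$ or $\lambda$. We write
$$
\cT:=\sum_iv^i\cdot\nabla_{x^i},\qquad \cF:=\sum_{i\neq j}E(x^i-x^j)\cdot\nabla_{v^i},\qquad \delta(x):=1-|x|.
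$$
The \textit{corrector} of a function $\vphi\in C^1(\overline\Gamma)$ is defined from the free dynamics by
$$
\chi[\vphi]:=\int_0^\infty\big(P_t^0\vphi-\<\vphi\>\big)\d t .
$$
Take a smooth $\varrho\geq0$ supported in $[1/2,2]$ with $\sum_{n\in\mathbb Z}\varrho(2^n\cdot)=1$. For dyadic $r\leq2$ set $E_r(x):=\varrho(|x|/r)E(x)$. When a pair $i<j$ is fixed, we abbreviate
$$
x=x^i-x^j,\qquad g=v^i-v^j,\qquad \alpha=\nabla_{v^i-v^j}\psi,
$$
and let $\tau$ be the first time at which $i$ or $j$ hits the wall under free motion. Then
$$
\cF\psi=\sum_r\sum_{i<j}a_r^{ij},\qquad a^{ij}_r:=\alpha\cdot E_r(x),\qquad \<a_r^{ij}\>=0,
$$
the last identity because $E_r$ is odd.

\begin{proposition}[Reduction to straight lines]\label{reduction}
There is $c>0$ such that
$$
\big\|\cF\chi[a_r^{ij}]-B_r^{ij}\big\|_{L^1(\Gamma)}\lesssim r^c,\qquad\text{where}\quad B_r^{ij}:=\int_0^\tau\cF\big(\alpha\cdot E_r(x+tg)\big)\d t .
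$$
\end{proposition}

We need three lemmas on the free motion, in which the particles are independent and the Lebesgue measure is invariant. For one particle, we write $(X_t,V_t)$ for the state, $t_n$ for the time of the $n$-th hit, and $u_n=|v|t_n$. The $n$-th flight starts at time $t_n$ from a point $y_n\in\p D$. Under both laws, the lengths $u_{n+1}-u_n$ are independent with density $u/2$ on $[0,2]$. In particular, the expected number of hits in a unit time interval is bounded. Under (K), the points $y_2,y_3,\dots$ are independent and uniform on the sphere.

\begin{lemma}\label{mixing}
For bounded $\vphi$, we have $\|P_t^0\vphi-\<\vphi\>\|_\infty\lesssim e^{-ct}\|\vphi\|_\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mixing}]
It suffices to check Doeblin's condition for one particle of unit speed. We have $u_1\leq2$, and $u_6-u_1$ has a positive continuous density on $(0,10)$. Require the next three lengths to be close to $\sqrt2$. Under (K), these are three steps of nearly a right angle with independent uniform azimuths, so their endpoint has a density bounded below. Thus $(y_9,u_9)$ has a density bounded below on $\p D\times[8,10]$. Under (R), the same holds for $u_9$, and $y_9$ is independent of it. The stationary law is obtained by choosing a chord according to the flux and a point on it according to length. The law at time $10$ therefore dominates a fixed multiple of the stationary law.
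\end{proof}

\begin{lemma}\label{variation}
Let $\p$ be the derivative with respect to a component of the initial velocity of one particle, and let $\delta_0$ be the initial distance of this particle to the wall. Its paths can be coupled so that
\begin{equation}\label{varbounds}
|\p V_t|\lesssim1,\qquad|\p X_t|\lesssim1+t,\qquad |\p t_n|\lesssim t_n\delta_0^{-1/2},\qquad\text{and in case (K)}\quad|\p X_t|\lesssim t\,\delta_0^{-1/2}.
\end{equation}
For $T\geq2/s_0+2$, let $\theta=\theta_0(\cdot/T)$, where $\theta_0$ is a fixed smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
\begin{equation}\label{formula}
\begin{aligned}
\p\chi[\vphi]={}&\EE\int_0^\infty\theta(t)\nabla\vphi(Z_t)\cdot\p Z_t\d t+\EE\sum_n\theta(t_n)\big(\vphi(Z_{t_n-})-\vphi(Z_{t_n+})\big)\p t_n\\
&-\p\<\vphi\>\int_0^\infty\theta\d t+O\big(e^{-cT}\|\vphi\|_{C^1}\big).
\end{aligned}
\end{equation}
Moreover, $\chi[\vphi]$ is bounded, locally Lipschitz in $\Gamma$, and solves $\cT\chi[\vphi]=\<\vphi\>-\vphi$. It extends continuously to non-tangential boundary states, and its value before a hit is the mean of its values after the hit.
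\end{lemma}

\begin{proof}[Proof of Lemma \ref{variation}]
Let the particle start from $x_0$ with velocity $v=|v|\omega$, and let $y=x_0+u_1\omega$ be the first exit point. Differentiating $|y|=1$ gives
$$
\p u_1=-u_1\frac{y\cdot\p\omega}{y\cdot\omega},\qquad y\cdot\omega=\sqrt{1-|x_0|^2+(x_0\cdot\omega)^2}\geq\max\big(u_1/2,\sqrt{\delta_0}\big).
$$
Hence $|\p u_1|+|\p y|\lesssim\min(1,t_1\delta_0^{-1/2})$. By rotation invariance, we can realise the path for $t>t_1$ as
$$
X_t=O\gamma(|v|t-u_1).
$$
Here $\gamma$ is a random path of unit speed that does not depend on $(x_0,v)$. The rotation $O$ takes a fixed unit vector to $y$ in case (K) and to $\omega$ in case (R), and is chosen smoothly near the given point. With $\Omega=(\p O)O^{-1}$, we get
\begin{equation}\label{exact}
\p X_t=\Omega X_t+(t\,\p|v|-\p u_1)\frac{V_t}{|v|},\qquad \p V_t=\Omega V_t+\p|v|\frac{V_t}{|v|},\qquad \p t_n=\frac{\p u_1-t_n\p|v|}{|v|}.
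\end{equation}
Before $t_1$ we have $\p X_t=t\,\p v$. This proves \eqref{varbounds}.

The first three terms of \eqref{formula} are the derivative of $\int\theta(P_t^0\vphi-\<\vphi\>)\d t$. For the remainder we may assume $\<\vphi\>=0$. Split $1-\theta$ into smooth pieces $\theta_k$ supported in $[k-1,k+1]$. The derivative of $\int\theta_kP^0_t\vphi\d t$ is the first line of \eqref{formula} with $\theta_k$ in place of $\theta$. By \eqref{exact}, it is the expectation of a functional of the path on $[k-1,k+1]$, with the deterministic parameters $\Omega$, $\p u_1$ and $\p|v|$. The conditional expectation of this functional given $Z_{k-1}$ is $O(k\|\vphi\|_{C^1})$.

Its expectation under a stationary law is zero. Indeed, a rotation and an affine change of clock of one particle map stationary laws to stationary laws, and $\vphi$ has mean zero under each of them. Lemma \ref{mixing} now gives the bound $ke^{-ck}\|\vphi\|_{C^1}$, which we sum over $k$.

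The same coupling applies to a variation of $x_0$, with $|\p u_1|+|\p y|\lesssim1/(y\cdot\omega)$. This gives the regularity of $\chi[\vphi]$. The equation and the boundary condition follow from the Markov property.
\end{proof}

The next lemma bounds the probability of an encounter when the initial positions carry the singular weight of the force. We call the two particles $1$ and $2$, and set $w:=|x^1-x^2|^{-2}$ and $\bar t:=\min(t,1)$.

\begin{lemma}\label{encounter}
Let $r\lesssim1$, $G_t:=\{|X^1_t-X^2_t|\leq r\}$ and $p\in\{1,9/8\}$. Then
\begin{align}
\iint w\,\PP(G_t,\ t<\tau)\d z^1\d z^2&\lesssim r^3(t+r)^{-2},\label{enc0}\\
\iint w^p\,\PP(G_t,\ t>\tau)\d z^1\d z^2&\lesssim r^3\,\bar t^{\,1-2p}.\label{enc1}
\end{align}
In case (R), the right-hand side of \eqref{enc1} can be replaced by $r^3$. Finally, for every $y\in\p D$ and $x^2\in D$,
\begin{equation}\label{enc2}
\int w\,\PP(|X_t^1-y|\leq r)\d z^1\lesssim\frac{r^3}{(t+r)^2}+\frac{r^3}{\bar t\,(\delta(x^2)+r)}.
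\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{encounter}]
For any $q\in\R^3$,
$$
\int_{|\xi|\leq r}\int|\xi+q-tv|^{-2}\d v\d\xi\lesssim\min(r^3t^{-2},r).
$$
This proves \eqref{enc0} and bounds the part of \eqref{enc2} before the first hit.

Start one particle from $x_0$, with velocity distributed by Lebesgue measure. Before the first hit, the density of $X_t$ is at most $t^{-3}$. We claim that its density $\rho_t(x_0,\cdot)$ on the event $\{t>t_1\}$ satisfies
\begin{equation}\label{density}
\rho_t(x_0,\xi)\lesssim\bar t^{\,-1}\,\one_{\delta(x_0)\leq t/s_0}\,\big(|\xi-x_0|+\delta(x_0)\big)^{-2},
\end{equation}
and that the last factor can be omitted in case (R).

Integration over the speed bounds $\rho_t$ by $Ct^{-1}$ times the occupation density of the unit-speed path between lengths $u_1$ and $t/s_0$. A chord chosen according to the flux has constant occupation density. This applies to the $n$-th flight for $n\geq1$ under (R), where the flight is independent of $u_n$. It applies for $n\geq2$ under (K), where the flight is independent of $u_{n-1}$. These flights contribute $O(1+t)$.

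For the first flight under (K), set $K(\xi,y):=(1-\xi\cdot y)/|\xi-y|^3$. Then $0\leq K\leq|\xi-y|^{-2}$, and $\int_{\p D}K(\xi,y)\d y=4\pi$ is the total solid angle. The occupation density of this flight is
$$
\frac1{4\pi^2}\int_{\p D}K(x_0,y)K(\xi,y)\d y\lesssim\min\big(|\xi-x_0|^{-2},\delta(x_0)^{-2}\big),
$$
because $y$ is at distance at least $|\xi-x_0|/2$ from one of the two points. This proves \eqref{density}.

Estimate \eqref{enc2} follows from $\int|x^1-x^2|^{-2}|\xi-x^1|^{-2}\d x^1\lesssim|\xi-x^2|^{-1}$. In case (R), the bound $r^3$ in \eqref{enc1} follows at once from \eqref{density}.

Consider \eqref{enc1} in case (K), and write $\delta_k=\delta(x^k)$. The paths are continuous, so the event requires $|x^1-x^2|\lesssim t+r$ and $\min(\delta_1,\delta_2)\lesssim t$. For $t\leq r$, this already gives the bound $tr^{3-2p}\lesssim r^3\bar t^{\,1-2p}$. Let $t>r$. If only one particle has hit the wall, we use the density bound $t^{-3}$ for the other and obtain $r^3\bar t^{\,-3}\cdot\bar t\cdot\bar t^{\,3-2p}$. If both have hit it, we use the Cauchy-Schwarz inequality and $\|\rho_t(x^k,\cdot)\|_{L^2}\lesssim\bar t^{\,-1}\delta_k^{-1/2}$. This gives
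$$
r^3\bar t^{\,-2}\int_{\delta_1\lesssim t}\delta_1^{-1/2}\int_{|x^1-x^2|\lesssim t}w^p\delta_2^{-1/2}\d x^2\d x^1\lesssim r^3\bar t^{\,-2}\,\bar t^{\,1/2}\,\bar t^{\,5/2-2p}.
$$
Here we used $2p<5/2$ and the fact that $\delta^{-1/2}$ has integral $O(R^{5/2})$ on every ball of radius $R$.
\end{proof}

From now on $T=C\log(4/r)$, with $C$ so large that $e^{-cT}\lesssim r^5$.

\begin{proof}[Proof of Proposition \ref{reduction}]
We may assume that $r$ is small and $(i,j)=(1,2)$. Apply \eqref{formula} to $a_r^{12}$. Wall hits of the other particles do not change $\alpha$, so the part $t<\tau$ of the first term gives exactly $B_r^{12}$.

We bound the other terms by functions of $(z^1,z^2)$. Each coefficient $E(x^k-x^l)$ of $\cF$ is either bounded by $w$ or is integrable in a third position. Since $w\geq1/4$, it suffices to estimate these terms in $L^1(w\d z^1\d z^2)$. Let $h:=r^\eps$, with $\eps>0$ to be chosen.

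\medskip\noindent\textit{Step 1: jumps and derivatives of $\alpha$.}
Jump terms occur only if the varied particle is $1$ or $2$, say $2$. Condition on its path, and use \eqref{enc2}, \eqref{varbounds} and $t_n\gtrsim\delta(x^2)$. The jump terms contribute at most
$$
CT^2r\int_D\delta^{-1/2}(\delta+r)^{-1}\d x^2\lesssim T^2r^{1/2}.
$$
In the time integral, the range $t\leq r^4$ contributes $O(r)$, and we discard it. By \eqref{enc1},
\begin{equation}\label{lower}
\iint w\,\EE\int_\tau^{2T}|E_r(X_t^1-X_t^2)|\d t\d z^1\d z^2\lesssim Tr .
\end{equation}
This controls the terms in which $\alpha$ is differentiated. Up to exchanging the particles, it remains to estimate
$$
J:=\EE\int_\tau^\infty\theta(t)\,\alpha\cdot(\p X_t^2\cdot\nabla)E_r(X^1_t-X^2_t)\d t .
$$

\noindent\textit{Step 2: the times $t\leq2h$.}
In case (R), Lemma \ref{encounter} bounds their contribution by $Ch$. In case (K), if $\delta(x^2)\geq t^{3/2}$, then $|\p X^2_t|\lesssim t^{1/4}$, and \eqref{enc1} bounds the norm of the integrand by $Ct^{-3/4}$.

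By stationarity of particle $1$, the unweighted measure of $G_t\cap\{\delta(x^2)<t^{3/2}\}$ is $O(r^3t^{3/2})$. On this set, H\"older's inequality and \eqref{enc1} with $p=9/8$ bound the norm of the integrand by
$$
C(t^{-5/4})^{8/9}(t^{3/2})^{1/9}=Ct^{-17/18}.
$$
The times $t\leq2h$ therefore contribute $O(h^{1/18})$.

\medskip\noindent\textit{Step 3: degenerate encounters.}
We attach a unit vector $n^k$ to the current state of particle $k$. In case (K) it is $V^k/|V^k|$. In case (R) it is the point at which the backward ray from $X^k$ meets $\p D$. Let $\zeta_0$ be a smooth cut-off equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set
$$
\zeta:=\prod_{k=1,2}\zeta_0\big(\delta(X^k)/h^2\big)\,\zeta_0\big(|n^k\cdot(V^1-V^2)|/h^2\big).
$$
By stationarity, $G_t\cap\{\zeta\neq1\}$ has unweighted measure $O(r^3h^2)$. By H\"older's inequality again, the part of $J$ with $t\geq h$ and the factor $1-\zeta$ contributes at most
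$$
CT\,h^{2/9}\int_h^{2T}\bar t^{\,-10/9}\d t\lesssim T^2h^{1/9}.
$$

\noindent\textit{Step 4: integration by parts.}
We are left with the integrand of $J$ multiplied by $\zeta\,\zeta_0(t/h)$. We split it according to the numbers of hits of the two particles. These numbers are locally constant on the support of $\zeta$, and at least one of them is positive. Suppose that particle $k$ is on its $m$-th flight, with $m\geq1$. Condition on its path before $t_m$ and on the whole path of the other particle. The flight is then determined by $n=n^k$:
$$
X_t^k=y_m+|v^k|(t-t_m)n\quad\text{in case (K)},\qquad X_t^k=n+(t-t_m)v^k\quad\text{in case (R)}.
$$
The density of $n$ on the sphere is the length of the chord divided by $2\pi$. On the support of $\zeta$, it is smooth and at least $h/\pi$.

The map $\Xi(t,n):=X^1_t-X^2_t$ has Jacobian $|X^k_t-y_m|^2|n\cdot(V^1-V^2)|$ in case (K) and $|n\cdot(V^1-V^2)|$ in case (R). On the support of $\zeta$, this is at least $h^6$. The expectation is a sum of integrals $\iint b\,(\p_lE_r)\circ\Xi\d t\d n$. By \eqref{exact}, the amplitudes $b$ are compactly supported and have $C^1$ norm at most $Th^{-C}$. With $Y_l$ the $l$-th column of $(D\Xi)^{-1}$,
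$$
\iint b\,(\p_lE_r)\circ\Xi\d t\d n=-\iint\div(bY_l)\,E_r\circ\Xi\d t\d n .
$$
We divide by the density of $n$, undo the conditioning and sum over the flights. By \eqref{lower}, this part contributes at most $CT^2h^{-C}r$, with an absolute exponent $C$. Choosing $\eps$ small concludes the proof.
\end{proof}

\section{Convergence to the Kac model}\label{s3}

Theorem \ref{main} will follow from the next two propositions.

\begin{proposition}[Well-posedness of the master equation]\label{core}
The closure of $(\cL,\cD)$ generates a strongly continuous contraction semigroup $S_t$ on $\{\vphi\in L^1:\vphi=\<\vphi\>\}$. A bounded weak solution is determined by its initial value.
\end{proposition}

\begin{proposition}[Perturbed test functions]\label{test}
Let $\mathcal G_\lambda$ be the generator of $P^\lambda_t$ on $L^1(\Gamma)$. For each $\psi\in\cD$, there are $\Psi_\lambda$ in its domain such that, as $\lambda\to0$,
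$$
\|\Psi_\lambda-\psi\|_{L^1}\to0\qquad\text{and}\qquad\|\nu^{-1}\mathcal G_\lambda\Psi_\lambda-\cL\psi\|_{L^1}\to0 .
$$
\end{proposition}

\begin{proof}[Proof of Proposition \ref{core}]
The operator is dissipative in $L^1$, since $\int\beta'(\psi)\cL\psi\leq0$ for convex $\beta$. By the Lumer-Phillips theorem, it suffices to show that a bounded distributional solution of $u=\cL u$ vanishes. Multiplying $u$ by a function of the total energy, we may assume that its support is bounded.

In both cases the equation has the form $mu=\sum_YY(k_YYu)$, with divergence-free vector fields $Y$. In case (K), by \eqref{iso}, $m=\prod_i\sqrt{e_i}$, $Y=\p_{ij}$ and $k_Y$ is positive and locally Lipschitz. In case (R), $m=1$ and $k_Y=1/N$. The fields $Y$ are then the components of $|g|^{-3/2}g\times\nabla_{v^i-v^j}$, which are smooth where $g\neq0$. By Friedrichs' commutator lemma, a mollification $u^\eps$ satisfies
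$$
mu^\eps=\sum_YY\big(k_YYu^\eps+R^\eps_Y\big)+R^\eps,\qquad R_Y^\eps,R^\eps\to0\ \text{ in }L^2_{\rm loc}.
$$
In case (R), $R_Y^\eps$ and $R^\eps$ come from the single and double commutators of the mollifier with $Y$. Testing with $\zeta^2u^\eps$, where $\zeta\in\cD$, and letting $\eps\to0$, we get
$$
\int m\zeta^2u^2\lesssim\sum_Y\int k_Y|Y\zeta|^2u^2 .
$$
In case (K), take $\zeta=\prod_i\zeta_0(e_i/\eta)$. Since $k_Y\lesssim e_i^{3/2}$ for $Y=\p_{ij}$, the right-hand side is $O(\eta^{1/2})$. In case (R), take $\zeta=\prod_i\zeta_0(|v^i|/\eta)\prod_{i<j}\zeta_0(|v^i-v^j|/\eta)$. The fields of the pair $(i,j)$ annihilate $|v^i-v^j|$, so the right-hand side is $O(\eta)$. Letting $\eta\to0$ gives $u=0$.

Since $\cD$ is a core, a bounded weak solution $f_N$ can be tested against $s\mapsto S_{t-s}\psi$. This gives $\int f_N(t)\psi=\int f_N(0)S_t\psi$, and hence uniqueness.
\end{proof}

The proof of Proposition \ref{test} uses three lemmas.

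\begin{lemma}\label{Dynkin}
If $\Psi$ is a linear combination of $\psi$ and of correctors, then $\Psi$ belongs to the domain of $\mathcal G_\lambda$, and $\mathcal G_\lambda\Psi=\cT\Psi+\sigma\lambda\cF\Psi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Dynkin}]
Start from a bounded density; it stays bounded. Tangential and simultaneous hits carry no flux, so they have probability zero. For every $R$, the flux and the integral of the forces over $\{|V_N|\leq R\}$ are finite. In bounded time, a trajectory therefore has almost surely finitely many hits, and receives a finite total impulse, while $|V_N|\leq R$.

Suppose that $t_\infty<\infty$ and that $|V_N|$ does not tend to infinity at $t_\infty$. The bound on the impulse shows that $|V_N|$ stays bounded, so there is a last hit. After it, conservation of energy keeps the particles apart, and the motion continues beyond $t_\infty$. This is a contradiction. Hence $\Psi(Z_t)=0$ near $t_\infty$.

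Between hits, the chain rule holds along almost every trajectory, because $\Psi$ is locally Lipschitz and the flow preserves volume. By Lemma \ref{variation}, the jumps of $\Psi$ at hits have conditional mean zero. Also $\cT\Psi+\sigma\lambda\cF\Psi\in L^1$, since $\nabla_v\Psi$ is bounded. Taking expectations gives
$$
P_t^\lambda\Psi-\Psi=\int_0^tP_s^\lambda(\cT\Psi+\sigma\lambda\cF\Psi)\d s .\qedhere
$$
\end{proof}

We next show that each dyadic scale produces the Landau operator with the weight $2\pi\log2$.

\begin{lemma}\label{log}
For a fixed pair $i<j$, the function
$$
M(x,V_N):=\int_0^\infty E(x)\cdot\nabla_{v^i-v^j}\big(\alpha\cdot E_1(x+tg)\big)\d t
$$
belongs to $L^1(\R^3\times\R^{3N})$, and
\begin{equation}\label{mean}
\int_{\R^3}M\d x=2\pi\log2\ \div_{v^i-v^j}\big[A(g)\nabla_{v^i-v^j}\psi\big].
\end{equation}
With $E':=\sum_{l\neq i,j}\big(E(x^i-x^l)-E(x^j-x^l)\big)$, we have in $L^1(\Gamma)$, as $r\to0$,
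\begin{equation}\label{expansion}
B_r^{ij}=r^{-3}M(x/r,V_N)+\int_0^\tau t\,\alpha\cdot(E'\cdot\nabla)E_r(x+tg)\d t+o(1).
\end{equation}
Both explicit terms are bounded in $L^1(\Gamma)$, uniformly in $r$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{log}]
Consider first the terms of $\cF$ that come from pairs other than $(i,j)$. When they act on $\alpha$, they contribute $O(\|E_r\|_{L^1})=O(r)$. When they act on $E_r$, they give the second term of \eqref{expansion}, whose norm is $O(\|\nabla E_r\|_{L^1})=O(1)$.

With $\xi=x+tg$, the pair $(i,j)$ contributes $\int_0^\tau I(t)\d t$, where
$$
I(t)=\big(E(x)\cdot\nabla_{v^i-v^j}\alpha\big)\cdot E_r(\xi)+2t|x|^{-3}\alpha\cdot(x\cdot\nabla)E_r(\xi).
$$
By scaling, $\int_0^\infty I\d t=r^{-3}M(x/r,V_N)$. Taking absolute values in $I$ would lose a logarithm. To avoid this, we use
$$
t(x\cdot\nabla)E_r(\xi)=t\big[(\xi\cdot\nabla)E_r(\xi)+2E_r(\xi)\big]-\frac{\rm d}{{\rm d}t}\big[t^2E_r(\xi)\big].
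$$
Thus $I=\tilde I-\dot W$, with $W(t):=2t^2|x|^{-3}\alpha\cdot E_r(\xi)\one_{|x|\geq4r}$. All terms vanish unless $t\leq(|x|+2r)/|g|$ and $t$ lies in an interval of length $4r/|g|$. Hence
$$
\int_0^\infty|\tilde I|\d t\lesssim\frac{\one_{|\Pi(g)x|\leq2r}}{r|x|^2|g|^2},\qquad |W(t)|\lesssim\frac{\one_{|x+tg|\leq2r}\one_{|x|\geq4r}}{r^2|x||g|^2}.
$$
The first bound is integrable in $(x,V_N)$, with an integral independent of $r$. Since $W(0)=W(\infty)=0$, this shows that $M\in L^1$. After the substitution $x=rx'$, dominated convergence also gives $\int_\tau^\infty\tilde I\d t\to0$ in $L^1(\Gamma)$.

For fixed $x$ and $V_N$, the positions $x^j$ for which $\tau$ lies in a given interval of length $4r/|g|$ have volume $O(\min(1,r/|g|))$. It follows that $\|W(\tau)\|_{L^1}\lesssim r\log^2(4/r)$. This proves \eqref{expansion}.

Finally, $\int M\d x=\div_{v^i-v^j}(\mathbb A\alpha)$, where, writing $x=b+u\hat g$ with $\hat g=g/|g|$ and $b\perp g$,
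$$
\mathbb A=\frac1{|g|}\int_{g^\perp}\iint_{u<u'}E(b+u\hat g)\otimes E_1(b+u'\hat g)\d u\d u'\d b .
$$
Both fields are odd, so the integral over $u>u'$ has the same value. Also $\int_\R E(b+u\hat g)\d u=2b/|b|^2$. Therefore
$$
\mathbb A=\frac1{|g|}\int_{g^\perp}\int_\R\frac{b\otimes b}{|b|^2}\,\frac{\varrho(|b+u'\hat g|)}{|b+u'\hat g|^3}\d u'\d b=\frac{\Pi(g)}{2|g|}\,4\pi\int_0^\infty\varrho(s)\frac{{\rm d}s}{s}=2\pi\log2\ A(g).\qedhere
$$
\end{proof}

Set $\chi_r:=\sum_{i<j}\chi[a_r^{ij}]$. Proposition \ref{reduction} and Lemma \ref{log} give
\begin{equation}\label{uniform}
\sup_r\|\cF\chi_r\|_{L^1}<\infty .
\end{equation}
A second corrector will allow us to replace $\cF\chi_r$ by its average.

\begin{lemma}\label{second}
For every $\eta>0$, there are smooth functions $\vphi_r$ such that
\begin{equation}\label{approx}
\limsup_{r\to0}\Big(\|\cF\chi_r-\vphi_r\|_{L^1}+\Big\|\<\vphi_r\>-\frac{2\pi N\log2}{|D|}\cL\psi\Big\|_{L^1}\Big)\leq\eta
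\end{equation}
and
\begin{equation}\label{secondbound}
\|\chi[\vphi_r]\|_{L^1}+r\|\cF\chi[\vphi_r]\|_{L^1}\leq C_\eta\log^2(4/r).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{second}]
In the first term of \eqref{expansion}, replace $M$ by an $L^1$-close function in $C_c^\infty$. In the second, insert a smooth cut-off that removes the region where $t$, $\delta(x^i+tv^i)$, $\delta(x^j+tv^j)$, or the distance from a third particle to $x^i$ or $x^j$ is smaller than $\eta'$. In both terms, also cut off the region where some $\delta(x^k)<\eta'$. Let $\vphi_r$ be the sum of the resulting functions over all pairs.

The cut-offs do not depend on $r$, and the errors are $O(\eta')$ in $L^1$, uniformly in $r$. The average of $r^{-3}M(x/r,V_N)$ tends to $|D|^{-1}\<\int M\d x\>$ in $L^1$. The average of the modified second term is $O_{\eta'}(r)$, by integration by parts in $x^i$. Together with \eqref{mean} and Proposition \ref{reduction}, this gives \eqref{approx}.

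Since $\|\vphi_r\|_{L^1}\lesssim1$ and $\|\vphi_r\|_{C^1}\lesssim r^{-4}$, Lemma \ref{mixing} gives $\|\chi[\vphi_r]\|_{L^1}\lesssim T$. For the derivative we use \eqref{formula}. There are no jump terms, because $\vphi_r$ vanishes near the wall, and $|\p\<\vphi_r\>|\lesssim r^{-1}$.

For a term of the first kind, $|\nabla\vphi_r\cdot\p Z_t|$ vanishes unless $|X^i_t-X^j_t|\lesssim r$. It is $O(r^{-4}(t+r))$ for $t<\tau$ and $O(r^{-4}T)$ afterwards. By \eqref{enc0} and \eqref{enc1}, with the range $t\leq r^4$ bounded directly, its contribution is $O(r^{-1}T^2)$. For a term of the second kind,
$$
|\nabla\vphi_r(Z_t)\cdot\p Z_t|\lesssim r^{-4}T\int_{\eta'}^{2/s_0}\one_{|X^i_{t+s}-X^j_{t+s}|\leq2r}\d s .
$$
The same two estimates, now used at times at least $\eta'$, again give $O(r^{-1}T^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
Fix $\eta\in(0,1)$ and define
$$
\Psi_\lambda:=\psi+\sigma\lambda\sum_{r\geq\lambda}\chi_r+\lambda^2\sum_{r\geq\lambda^{1-\eta}}\chi[\vphi_r].
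$$
Then $\|\Psi_\lambda-\psi\|_{L^1}\leq C_\eta\lambda\log^3(1/\lambda)$. By Lemmas \ref{variation} and \ref{Dynkin},
$$
\begin{aligned}
\mathcal G_\lambda\Psi_\lambda={}&\sigma\lambda\sum_{r<\lambda}\sum_{i<j}a^{ij}_r+\lambda^2\sum_{\lambda\leq r<\lambda^{1-\eta}}\cF\chi_r+\sigma\lambda^3\sum_{r\geq\lambda^{1-\eta}}\cF\chi[\vphi_r]\\
&+\lambda^2\sum_{r\geq\lambda^{1-\eta}}\big(\cF\chi_r-\vphi_r+\<\vphi_r\>\big).
\end{aligned}
$$
In $L^1$, the first sum is $O(\lambda^2)$, because $\|a_r^{ij}\|_{L^1}\lesssim r$. The second is $O(\eta\nu+\lambda^2)$ by \eqref{uniform}. The third is $O_\eta(\lambda^{2+\eta}\log^2(1/\lambda))$ by \eqref{secondbound}. The last sum has $(1-\eta)\log(1/\lambda)/\log2+O(1)$ terms. By \eqref{approx} and \eqref{nu},
$$
\limsup_{\lambda\to0}\|\nu^{-1}\mathcal G_\lambda\Psi_\lambda-\cL\psi\|_{L^1}\lesssim\eta .
$$
We conclude by letting $\eta$ tend to zero slowly with $\lambda$.
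\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Trotter-Kurtz theorem \cite[Chapter 1, Theorem 6.1]{EK} states that contraction semigroups converge, uniformly on bounded time intervals, if every element of a core has approximations as in Proposition \ref{test}. Thus $P^\lambda_{t/\nu}\vphi\to S_t\vphi$ in $L^1$ whenever $\vphi=\<\vphi\>$. Since $\cR$ commutes with $S_t$, this proves the theorem when $F^0_N=\<F^0_N\>$.

For fixed $s$ and $0\leq\vphi\in C_c(\Gamma)$, continuous dependence of trajectories gives $P_s^\lambda\vphi\to P^0_s\vphi$ almost everywhere. Since $\int P_s^\lambda\vphi\leq\int P^0_s\vphi$, the convergence holds in $L^1$. By density it holds for all $\vphi\in L^1$. Moreover, $P^0_s\vphi\to\<\vphi\>$ in $L^1$ as $s\to\infty$, by Lemma \ref{mixing}. We write $P^\lambda_{t/\nu}=P^\lambda_{t/\nu-s}P^\lambda_s$, and let first $\lambda\to0$ and then $s\to\infty$.
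\end{proof}

\section{Pass to the Landau equation}\label{s4}

Theorem \ref{main} shows that $S_t$ preserves positivity and upper bounds. It preserves mass, because $\int\cL\psi=0$ on $\cD$. Hence $f_N(t):=S_t(f^0)^{\otimes N}$ is the bounded weak solution of the master equation, and the inner limit in Theorem \ref{chaos} is $|D|^{-m}f_{N,m}(t)$.

In case (R), $f_N$ solves \eqref{master}. Under Assumption \ref{data}, Feng-Wang \cite[Theorems 1.1 and 1.4]{FW} prove that the marginals of the bounded weak solution of \eqref{master} converge to $f(t)^{\otimes m}$ in $L^1$. This proves Theorem \ref{chaos} in case (R).

The averaged model of case (K) needs its own argument. We describe a radial density by the law $\mu=\sqrt e\,p(e)\d e$ of the energy, and set
$$
P(e):=\mu([0,e]),\qquad a_p(e):=\int_0^\infty\min(e,e_*)^{3/2}p(e_*)\d e_* .
$$
By \eqref{iso}, the weak form of \eqref{Landau} is
\begin{equation}\label{radial}
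\frac{\rm d}{{\rm d}t}\int\phi\d\mu_t=\frac12\iint\mathcal Q\phi\d\mu_t\d\mu_t,\qquad\phi\in C_c^\infty([0,\infty)),
\end{equation}
where
$$
\mathcal Q\phi(e,e_*):=\kappa\,\frac{\min(e,e_*)\big(\phi''(e)+\phi''(e_*)\big)+\frac32\operatorname{sgn}(e_*-e)\big(\phi'(e)-\phi'(e_*)\big)}{\sqrt{\max(e,e_*)}}
$$
is bounded and continuous.

\begin{proposition}[Weak-strong uniqueness]\label{unique}
Let $f$ be the classical solution of \eqref{Landau} with radial initial value bounded by a multiple of a Maxwellian. Let $\mu_t$ be a weakly continuous family of probability measures that solves \eqref{radial} with the same initial value. If the entropy of $\mu_t$ relative to a Maxwellian is bounded, then $\mu_t$ is the law of the energy under $f(t)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{unique}]
On bounded time intervals, $f$ is bounded by a multiple of a Maxwellian \cite[Theorems 1.2 and 2.3]{GS}. It solves $\p_tf=(A*f):\nabla^2f+8\pi f^2$, where $A*f$ is bounded, Lipschitz and at least $c(1+|v|)^{-3}\operatorname{Id}$. The interior gradient estimate loses only a power of $|v|$, so $|v||\nabla f|\lesssim t^{-1/2}$. Let $q$ and $Q$ correspond to $f$ as $p$ and $P$ do to $\mu$. Then
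$$
\beta(t):=\kappa\big(2\|eq'\|_\infty+\tfrac32\|q\|_\infty\big)
$$
is locally integrable in time.

Equation \eqref{radial} gives $\p_tP=\kappa[(a_pp)'-a_p'p+\frac32Pp]$. Therefore $H:=P-Q$ solves, in distributions on $e>0$,
$$
\p_tH=(kH')'+bH'+\Sigma,
$$
with
$$
k=\frac{\kappa a_p}{\sqrt e},\qquad b=\frac{3\kappa}2\Big(\frac{P}{\sqrt e}-\int_e^\infty p\Big),\qquad\Sigma=\kappa\Big(a_{p-q}\,q'+\frac32Hq\Big).
$$
The function $e_*\mapsto\min(e,e_*)^{3/2}/\sqrt{e_*}$ has total variation $2e$. Hence $|a_{p-q}|\leq2e\|H\|_\infty$ and $|\Sigma|\leq\beta\|H\|_\infty$. Away from $e=0$, the coefficient $k\geq0$ is Lipschitz, $b$ is bounded, and $b'\geq-\frac34\kappa e^{-3/2}$.

For $\eta>0$, set $\ell(t):=\eta+\int_0^t\beta\|H\|_\infty\d s$ and $U:=(\pm H-\ell)_+$. The entropy bound makes the measures $\mu_t$ tight and uniformly integrable. So $U$ is supported in an interval $[e_-,e_+]\subset(0,\infty)$ that does not depend on time.

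Mollify the equation in $e$. Since $H'$ is bounded in $L^1$, Friedrichs' lemma shows that the commutators tend to zero in $L^1_{\rm loc}$. Kato's inequality then gives
$$
\frac{\rm d}{{\rm d}t}\int U\d e\leq-\int b'U\d e\leq\tfrac34\kappa e_-^{-3/2}\int U\d e .
$$
Thus $U=0$, that is, $\|H(t)\|_\infty\leq\ell(t)$. Letting $\eta\to0$ and applying Gr\"onwall's lemma, we obtain $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chaos} in case (K)]
Let $f^0\leq C_0\mathcal M$, with $\mathcal M$ a centred Maxwellian of unit mass. Since $\mathcal M^{\otimes N}$ is stationary, $f_N(t)\leq C_0^N\mathcal M^{\otimes N}$.

For $\psi\in C_c^\infty([0,\infty)^N)$ and the cut-offs $\zeta$ in the proof of Proposition \ref{core}, we have $\cL(\zeta\psi)\to\cL\psi$ in $L^1$. So the weak formulation holds for these test functions too. The coefficients of \eqref{iso} are integrable against $f_N$. The superposition principle \cite[Theorem 2.5]{Trevisan} therefore provides a continuous process that solves the martingale problem for $\cL$ and has marginals $f_N(t)$. This process conserves the total energy.

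Let $\mu^N_t$ be the empirical measure of its energies. For $\phi\in C_c^\infty([0,\infty))$, the integrated form of \eqref{radial} holds for $\mu^N$ up to a diagonal term $O(1/N)$ and a martingale with quadratic variation $O(1/N)$. Hence $\mu^N$ is tight among weakly continuous paths, and every limit solves \eqref{radial} almost surely.

By Sanov's theorem and the bound on $f_N$, the entropy of the limit $\mu_t$ relative to $\mathcal M$ is almost surely at most $\log C_0$. This holds for rational $t$, and then for all $t$ by lower semicontinuity. Proposition \ref{unique} identifies the limit. Finally, $f_N$ is symmetric and radial in each variable, so $f_{N,m}(t)\rightharpoonup f(t)^{\otimes m}$.
\end{proof}

\section{Pass to specular walls}\label{s5}

It remains to replace the law (K) by mirrors. The idea that small specular hollows can imitate a random reflection law is due to Plakhov \cite{Plakhov} and Angel-Burdzy-Sheffield \cite{ABS}. We need a version for repeated reflections of interacting particles.

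\begin{proposition}\label{vessel}
Fix $N$, $\lambda$, $\sigma=1$ and a bounded initial density on $\Gamma$. There are random vessels $D\subset D^\eta\subset(1+\eta)D$, each bounded by finitely many pieces of planes and spheres, with the following property. For every $t$, the law of $Z_t$ under the specular dynamics in $D^\eta$, averaged over the vessel, converges weakly as $\eta\to0$ to its law under (K).
\end{proposition}

By a \textit{pattern} we mean a random system of hollows carved in the block $(0,1)^2\times(-1,0)$ and open only towards its top face. We give the rays arriving at that face the normalised flux measure. By Poincar\'e recurrence, almost every ray leaves after finitely many regular reflections.

\begin{lemma}\label{pattern}
For every $\eta>0$, there is a pattern such that, for all incoming rays outside a set of measure $\eta$, the law of the outgoing direction is within $\eta$ of the cosine law in $d_{\rm BL}$.
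\end{lemma}

\begin{proof}[Proof of Lemma \ref{pattern}]
Consider a particle of unit speed in a cube with specular walls, whose direction is resampled uniformly at rate one. This process preserves the uniform law and is symmetric under time reversal. Unfolding the cube gives Doeblin's condition. Applying it forwards and backwards in time, we find for each $\eps>0$ a time $s$ at which the law dominates $1-\eps$ times the uniform law, for every initial state.

Let $\vartheta$ be the first positive time at which the particle hits a small square window at the centre of the top face. Let $m$ be the mean of $\vartheta$ under the uniform law. The Markov property at time $s$ gives
$$
(1-\eps)m-\PP_z(\vartheta\leq s)\sup_{z'}\EE_{z'}\vartheta\ \leq\ \EE_z\vartheta\ \leq\ m+\frac{s}{1-\eps}.
$$
As the window shrinks, $m\to\infty$. Also $\PP_z(\vartheta\leq s)\to0$ in mean, both for uniform $z$ and for $z$ entering through the window according to the flux. Since $\eps$ is arbitrary, $\EE_z\vartheta/m\to1$ in mean over the entering states.

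By time reversal, the exit state from a uniform start has density proportional to $\EE_{\cR z}\vartheta$ with respect to the flux. The law of its direction therefore tends to the cosine law. Coupling at time $s$ shows that the same is true, in mean, for a start at the window. We fix a small window.

Next we replace the resampling by a Poisson cloud of specular balls of radius $\rho$ and intensity $(\pi\rho^2)^{-1}$. A ball scatters isotropically. By Gallavotti's theorem \cite{Gallavotti}, the billiard path converges in law to the process above as $\rho\to0$. We fix a small $\rho$.

Place a copy of this cavity in the block, under a thin roof, and connect its window to the top face by a shaft. If the roof is thin enough, few rays touch the sides of the shaft. The shaft takes up a fixed fraction of the top face. Divide the rest of that face into squares smaller than the thickness of the roof, and repeat the construction independently under each square. After finitely many generations, the shafts cover all but an arbitrarily small part of the face.
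\end{proof}

\begin{proof}[Proof of Proposition \ref{vessel}]
Take a convex polyhedron between $D$ and $(1+\eta/2)D$. Cover its faces, up to an area $\eta$, by square tiles of a small side $h$. Behind each tile, carve an independent scaled copy of the pattern of Lemma \ref{pattern}.

We may restrict the initial density to a bounded range of the conserved Hamiltonian. Then velocities and forces are bounded, and the density stays bounded in every vessel. In bounded time, the expected number of arrivals with data in a given set is thus at most a constant times the flux of that set. So the uncovered area and the exceptional rays of Lemma \ref{pattern} are met with probability $O(\eta)$.

On the scale of a tile, the force is $O(h)$. Let $h\to0$ with $\eta$ fixed. For almost every arrival and realisation of the pattern, the duration of the excursion then tends to zero, and the exit velocity tends to that of the free ray. By Egorov's theorem and the flux bound, we can choose $h=h(\eta)$ so that these errors tend to zero in probability as $\eta\to0$.

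We now argue by induction on the number of arrivals at the wall. Under (K), there are almost surely finitely many hits in bounded time. They are transversal and occur at distinct points and distinct times. Suppose that the paths up to the $n$-th arrival converge in law. With probability tending to one, this arrival is then at a tile that has not been visited, whose pattern is independent of the past. The conditional law of the exit direction therefore tends to the cosine law, while the position and the speed change by $o(1)$. Continuous dependence for \eqref{Newton} extends the convergence up to the next arrival. A fixed time $t$ is almost surely not a hitting time, so $Z_t$ converges in law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mirror}]
Consider the quantity
$$
\Delta_N:=\int_0^\infty e^{-t}\,\EE\,d_{\rm BL}\big(\mu_N(t/\nu),\one_Df(t)/|D|\big)\d t .
$$
By Theorem \ref{chaos} with $m=2$ and dominated convergence, we can choose $\lambda_N\to0$ such that $\Delta_N\to0$ under (K). By Proposition \ref{vessel}, we can choose $\eta\leq1/N$ such that the mean of $\Delta_N$ over the vessels $D^\eta$ exceeds its value under (K) by at most $1/N$. Some realisation $D_N$ gives a value no larger than this mean, which proves the theorem.
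\end{proof}

\end{document}
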